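\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\ZZ{\mathbb Z}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\cc{\mathfrak c}
\def\A{\mathcal A}
\def\X{\mathcal X}
\def\ot{\otimes}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codepth}{codepth}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremx}{\bf Theorem}
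\newtheorem*{qn}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{On Tor-vanishing and Tor-persistence of generalized Golod rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a generalized Golod ring and let $M$, $N$ be finitely generated modules with $\Tor^R_i(M,N)=0$ for $i\gg0$. Shekhar and Gupta showed that one of the two modules has curvature at most one. We prove that one of them has complexity at most $\codepth R-2$, unless $R$ is a complete intersection, and we determine all pairs of complexities that occur in a given codepth.

We then show that curvature one cannot be excluded even when $M=N$: there is an Artinian generalized Golod ring with a nonfree module $M$ such that $\Tor_i(M,M)=0$ for all $i>0$. This answers the Tor-persistence question of Avramov, Iyengar, Nasseh and Sather-Wagstaff in the negative. As applications, we show that Tor-persistence can fail for Gorenstein rings, that it can be lost modulo a regular element, and that a bounded Betti sequence need not be eventually constant.
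\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,k)$ be a commutative Noetherian local ring, and let $M$ and $N$ be finitely generated $R$-modules. We study what the vanishing of $\Tor^R_i(M,N)$ for $i\gg0$ says about the minimal free resolutions of $M$ and $N$. If it always forces one of the resolutions to be finite, then $R$ has the \emph{Tor-vanishing property}. If it does so whenever $M=N$, then $R$ is \emph{Tor-persistent}. The first property already fails for complete intersections of codimension two. The second is known for complete intersections \cite{AB}, for Golod rings, rings of small codepth and their quotients by regular sequences \cite{AINS}, and for rings with $\m^3=0$ \cite{LMS}. The following question goes back to a remark of \c{S}ega \cite{Sega}.

\begin{qn}{\rm(Avramov, Iyengar, Nasseh and Sather-Wagstaff \cite{AINS})}
Is every commutative Noetherian ring Tor-persistent?
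\end{qn}

The generalized Golod rings of Avramov \cite{Av94} are a natural class on which to test such questions. They include complete intersections, Golod rings and all rings of codepth at most three, where $\codepth R=\edim R-\depth R$. The Poincar\'e series of their modules are rational with a common denominator, and the growth of their Betti sequences was analyzed by Sun \cite{Sun}. Lyle and Monta\~no \cite[Theorem 4.3]{LM} treated Cohen--Macaulay generalized Golod rings whose multiplicity is small compared with the codimension and the Loewy length. There, vanishing of Tor forces one module to have bounded Betti numbers. For arbitrary generalized Golod rings one has the following result.

\begin{theoremx}\label{SG}{\rm(Shekhar and Gupta, \cite[Lemma 3.3, Theorem 3.4]{SG})}
Over a generalized Golod ring $R$, every module has curvature $0$, $1$ or $\curv_Rk$. If $\Tor^R_i(M,N)=0$ for $i\gg0$, then $\min\{\curv_RM,\curv_RN\}\le1$.
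\end{theoremx}

This theorem gives no bound on the degree of growth of the smaller Betti sequence. It also leaves open whether curvature one can occur when $M=N$, that is, whether generalized Golod rings are Tor-persistent. We settle both points. Write $\nu(R)$ for the order of the pole of the Poincar\'e series $P^R_k(t)$ at $t=1$, and $\cx_RM$ for the complexity of $M$. Complete intersections are covered by \cite{AB}, so we exclude them. Our first result is the following (see Theorem \ref{bound} and Example \ref{sharp}).

\begin{theoremx}\label{inbound}
Let $R$ be a generalized Golod ring of codepth $c$ which is not a complete intersection. Then $\nu(R)\le c-2$. If $\Tor^R_i(M,N)=0$ for $i\gg0$ and $\cx_RM\le\cx_RN$, then one of the following holds:
\begin{enumerate}
\item $\cx_RM+\cx_RN\le\nu(R)\le c-2$;
\item $\cx_RM\le\nu(R)\le c-2$ and $\curv_RN=\curv_Rk>1$.
\end{enumerate}
For each $c\ge2$ there is such a ring with $\nu(R)=c-2$ over which every pair of complexities allowed by $(1)$ or $(2)$ occurs.
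\end{theoremx}

The proof shows that every module of finite complexity over such a ring has complexity at most $c-2$. For generalized Golod rings, this answers Avramov's question whether finite complexity is bounded by the codepth \cite[\S4.3]{Av98}.

Our second result gives a negative answer to the Question, already among generalized Golod rings (see Theorem \ref{main}).

\begin{theoremx}\label{inmain}
Let $k$ be an infinite field of characteristic different from $2$. There is an Artinian generalized Golod $k$-algebra $R'$ with a module $M$ such that
\[
\Tor^{R'}_i(M,M)=0\ \text{ for all } i>0\qquad\text{and}\qquad \beta^{R'}_i(M)=128\ \text{ for all } i\ge0.
\]
\end{theoremx}

This ring has $\nu(R')=2$, the least value that Theorem \ref{inbound} permits. It has the form $R[y]/(y^2)$, where $R[[y]]$ is Tor-persistent. So Tor-persistence does not pass to quotients by regular elements, which answers a second question of \cite{AINS} (see Corollary \ref{deform}). The ring $R$ has a module whose Betti numbers repeat the pattern $36,28,28,36$. Hence bounded Betti sequences need not be eventually constant, and Betti sequences need not be eventually nondecreasing (see Corollary \ref{betti}); both problems are discussed in \cite[\S4.3]{Av98}. There are also Gorenstein examples (see Corollary \ref{gor}).

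In \S\ref{prel} we state the results that we quote. Theorems \ref{inbound} and \ref{inmain} are proved in \S\ref{results}. For the first, we compare $\nu(R)$ with the depth of the algebra $\Ext_R(k,k)$. For the second, we construct a ring with a Koszul cycle of degree three such that killing the cycle leaves the homology bounded. The construction starts from a pure resolution and involves a generic choice, so the ring is large and is not given by explicit equations. Applications are in \S\ref{appl}.

{\bf Local rings are commutative and Noetherian, and modules over them are finitely generated. Unadorned tensor products and dimensions are taken over $k$.}

\section{Preliminaries}\label{prel}

Our general reference for resolutions and DG algebras is \cite{Av98}.

\begin{definition}{\rm(Complexity, curvature)}
For a module $M$ over $(R,\m,k)$, put $\beta^R_n(M)=\dim\Tor^R_n(M,k)$ and $P^R_M(t)=\sum_n\beta^R_n(M)t^n$. The complexity $\cx_RM$ is the least integer $e\ge0$ with $\beta^R_n(M)=O(n^{e-1})$, or $\infty$ if there is none. The curvature is $\curv_RM=\limsup_n\beta^R_n(M)^{1/n}$.
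\end{definition}

Let $R\langle X\rangle$ be an acyclic closure of $k$. The variables in $X_1$ kill a minimal generating set of $\m$. For $n\ge1$, those in $X_{n+1}$ kill an arbitrarily chosen basis of $H_n(R\langle X_{\le n}\rangle)$. Gulliksen and Schoeller proved that $\partial R\langle X\rangle\subseteq\m R\langle X\rangle$; see \cite[\S6.3]{Av98}. The algebra $\Ext_R(k,k)$ is the enveloping algebra of the homotopy Lie algebra $\pi(R)$. See \cite[\S10]{Av98} for this and for the Poincar\'e--Birkhoff--Witt (PBW) theorem.

\begin{definition}\label{gg}{\rm(Generalized Golod rings)}
The ring $R$ is generalized Golod of level at most $q$ if it satisfies the following equivalent conditions \cite[\S1]{Av94}.
\begin{enumerate}
\item The Lie algebra $\pi^{>q}(R)$ is free, so its enveloping algebra is a tensor algebra.
\item The DG algebra $U=R\langle X_{\le q}\rangle$ has a trivial Massey operation. That is, to all finite sequences of homogeneous classes $v_i\in H_{>0}(U)$ one can assign elements $\gamma(v_1,\dots,v_n)\in U$ such that $\gamma(v)$ represents $v$ and
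\[
\partial\gamma(v_1,\dots,v_n)=\sum_{i=1}^{n-1}\overline{\gamma(v_1,\dots,v_i)}\,\gamma(v_{i+1},\dots,v_n),\qquad \bar a=(-1)^{|a|+1}a.
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{avr}{\rm(Avramov \cite{Av94}; see \cite[Theorem 2.6]{SG})}
If $R$ is generalized Golod, there is $d_R(t)\in\ZZ[t]$ such that $d_R(t)P^R_M(t)\in\ZZ[t]$ for all $M$, and $d_R(t)P^R_k(t)$ is a product of polynomials $1+t^{2i+1}$.
\end{theorem}

Thus $\nu(R)$ is the multiplicity of $1$ as a root of $d_R(t)$.

\begin{theorem}\label{nonci}
Let $R$ be a local ring which is not a complete intersection.
\begin{enumerate}
\item {\rm(Halperin \cite{Hal})} One has $\pi^n(R)\ne0$ for all $n\ge1$.
\item {\rm(Wiebe \cite{Wie})} The zeroth Fitting ideal of $\m$ is zero. Equivalently, in the Koszul complex $K^R$ on minimal generators of $\m$, every product of $\edim R$ cycles of degree one is zero.
\end{enumerate}
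\end{theorem}

The next two results are needed only for Theorem \ref{inmain}.

\begin{theorem}\label{pure}{\rm(Eisenbud and Schreyer \cite{ES}, Herzog and K\"uhl \cite{HK})}
Let $k$ be a field and let $d_0<\dots<d_n$ be integers. There is a nonzero graded $k[a_1,\dots,a_n]$-module of finite length whose minimal resolution has its $i$-th term generated in degree $d_i$. Its Betti numbers are proportional to the numbers $\prod_{j\ne i}|d_j-d_i|^{-1}$.
\end{theorem}

For subspaces $\X\subseteq\Hom_k(T,S)$ and $Z\subseteq T$, let $\X Z$ be the span of all $\phi(Z)$ with $\phi\in\X$.

\begin{theorem}\label{blow}{\rm(King \cite{King}, Derksen and Makam \cite[Theorem 1.8]{DM})}
Let $k$ be infinite, let $\dim T=\dim S<\infty$, and let $\X\subseteq\Hom_k(T,S)$ be a subspace. Suppose that, after extending scalars to the algebraic closure, $\dim\X Z\ge\dim Z$ for every subspace $Z$ of $T$. Then $\X\ot\operatorname{Mat}_r(k)$ contains an isomorphism $T^r\to S^r$ for every sufficiently large $r$.
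\end{theorem}

Here King's criterion says that a basis of $\X$ lies outside the null cone for $\mathrm{SL}(T)\times\mathrm{SL}(S)$, which is the hypothesis in \cite{DM}.

\section{Main Results}\label{results}

\subsection{The bound on complexity}

Put $E=\Ext_R(k,k)$. Modules over $E$ and its quotients are graded left modules, not necessarily finitely generated. Their Ext groups are the graded ones, taken in all internal degrees. We write $h_W(t)$ for the Hilbert series of $W$. The first lemma is a standard estimate of grade.

\begin{lemma}\label{grade}
Let $\Gamma$ be the enveloping algebra of a finite dimensional, positively graded Lie algebra whose even part has dimension $n$. Let $W$ be a nonnegatively graded $\Gamma$-module with $\sum_{i\le m}\dim W^i=O(m^\delta)$. Then $\Ext^p_\Gamma(W,\Gamma)=0$ for $p<n-\delta$.
\end{lemma}

\begin{proof}
For the PBW filtration, $\gr\Gamma$ is the tensor product of a polynomial ring $S$ in $n$ variables and a finite dimensional exterior algebra. Hence $\gr\Gamma\cong\Hom_S(\gr\Gamma,S)$ up to a shift.

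Suppose that $W$ is finitely generated, and filter it using a finite set of homogeneous generators. Then $\gr W$ is a finite $S$-module of Krull dimension at most $\delta$. Therefore
\[
\Ext^p_{\gr\Gamma}(\gr W,\gr\Gamma)\cong\Ext^p_S(\gr W,S)=0\quad\text{for } p<n-\delta.
\]
Lift a resolution of $\gr W$ by finite free modules to a filtered free resolution $F$ of $W$. Each term of $\Hom_\Gamma(F,\Gamma)$ has an exhaustive filtration that is bounded below, and the associated graded complex computes the groups just displayed. This proves the claim for $W$.

In general, $W$ is the union of the submodules generated in degrees at most $m$. The successive quotients are finitely generated and satisfy the growth condition. Vanishing of $\Ext^p_\Gamma(-,\Gamma)$ passes to the union by Auslander's lemma.
\end{proof}

\begin{proposition}\label{depth}
Let $R$ be generalized Golod and not a complete intersection. Then $\Ext^p_E(k,E)=0$ for $p\le\nu(R)$.
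\end{proposition}

\begin{proof}
Put $\nu=\nu(R)$ and $\pi=\pi(R)$. Let $E'$ and $\Gamma$ be the enveloping algebras of $\pi^{>q}$ and $\pi/\pi^{>q}$. For some $q$, the algebra $E'$ is a tensor algebra. This remains true for larger $q$. Indeed, by PBW the old algebra is free over the new one, so the new one has global dimension at most one. By Theorem \ref{nonci}(1), we may thus assume that the even part of $\pi/\pi^{>q}$ has dimension $n>\nu$.

Let $J=EE'_+=E'_+E$, so that $\Gamma=E/J$. Since $E$ and $E'_+$ are free over $E'$ on both sides, $J$ is free over $E$ on both sides. Thus $\Tor^E_i(\Gamma,k)=0$ for $i>1$. The $\Gamma$-module $W=\Tor_1^E(\Gamma,k)$ is isomorphic, as a graded vector space, to the space of generators of $E'$. By PBW,
\[
P^R_k(t)=\frac{h_\Gamma(t)}{1-h_W(t)},\qquad\text{so}\qquad h_W(t)=1-\frac{h_\Gamma(t)}{P^R_k(t)}.
\]
By Theorem \ref{avr}, $h_W$ has no pole in $|t|<1$, and it has a pole of order $n-\nu$ at $1$. Evaluating at $1-1/m$ gives $\sum_{i\le m}\dim W^i=O(m^{n-\nu})$.

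Lemma \ref{grade} now shows that $\Ext^p_\Gamma(W,\Gamma)=0$ for $p<\nu$ and $\Ext^p_\Gamma(k,\Gamma)=0$ for $p<n$. The spectral sequence
\[
\Ext^p_\Gamma(\Tor^E_i(\Gamma,k),\Gamma)\Longrightarrow\Ext^{p+i}_E(k,\Gamma)
\]
yields $\Ext^p_E(k,\Gamma)=0$ for $p\le\nu$.

By induction each $J^i$ is a free left $E$-module, so $J^i/J^{i+1}$ is free over $\Gamma$. Being degreewise finite, it is a product of shifts of $\Gamma$ in the graded category. Hence $\Ext^p_E(k,E/J^i)=0$ for $p\le\nu$ and all $i$. Finally, $E=\varprojlim E/J^i$ in the graded category, and the Milnor exact sequence gives the result.
\end{proof}

The least $p$ with $\Ext^p_E(k,E)\ne0$ is called the depth of $E$. It is at most $\codepth R$ by a theorem of F\'elix, Halperin, Jacobsson, L\"ofwall and Thomas \cite{FHJLT}; see also \cite{AV}. We need a strict inequality, and obtain it from an Adams tower and Wiebe's theorem. Briggs, Grifo and Pollitz \cite{BGP} use nilpotence in the Koszul complex in a similar way to bound support varieties.

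For a complex $C$ put $H^*(C)=\Ext_R(C,k)$. Given a bounded complex $C_0$ of finite free modules, define $C_{i+1}=\m\ot^{\mathbf L}_RC_i$ and $D_i=k\ot^{\mathbf L}_RC_i$. There are exact triangles $C_{i+1}\to C_i\to D_i\to C_{i+1}[1]$ in the derived category of $R$.

\begin{lemma}\label{tower}
Each map $C_{i+1}\to C_i$ induces zero on $H^*$. If $\Ext^p_E(k,E)=0$ for $p<b$, then every morphism $k[s]\to C_0$ factors through $C_b\to C_0$.
\end{lemma}

\begin{proof}
By adjunction, every morphism from $C_i$ to a shift of $k$ factors through $D_i$. This proves the first claim and gives exact sequences
\[
0\to H^*(C_{i+1}[1])\to H^*(D_i)\to H^*(C_i)\to0 .
\]
The complex $D_i$ is a degreewise finite, bounded below sum of shifts of $k$, so it is also their product. Hence $H^*(D_i)$ is free over $E$, and morphisms $k[s]\to D_i$ correspond bijectively to degree zero $E$-linear maps $H^*(D_i)\to H^*(k[s])$. The sequences above splice to a free resolution of $H^*(C_0)$. This module has finite length, so $\Ext^p_E(H^*(C_0),E)=0$ for $p<b$.

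Suppose that the given morphism has been lifted to $f\colon k[s]\to C_i$ with $i<b$. If $i=0$, then $H^*(f)=0$. If $i>0$, the vanishing of $\Ext^i_E(H^*(C_0),E)$ extends $H^*(f)$ to $H^*(D_{i-1}[-1])$. The extension comes from a morphism $k[s]\to D_{i-1}[-1]$. Subtract its composite with $D_{i-1}[-1]\to C_i$ from $f$. This does not change the induced map to $C_{i-1}$, and it makes $H^*(f)=0$. In both cases the composite $k[s]\to D_i$ is now zero, so $f$ lifts to $C_{i+1}$.
\end{proof}

\begin{proposition}\label{nu}
Let $R$ be generalized Golod and not a complete intersection. Then $\nu(R)\le\codepth R-2$ and $\soc R\subseteq\m^{\nu(R)+1}$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{depth} and Lemma \ref{tower} with $C_0=R$, $s=0$ and $b=\nu(R)+1$. The image of $H_0(C_b)\to R$ is $\m^b$, which proves the second assertion.

For the first, complete $R$ and factor out a maximal regular sequence that is part of a minimal generating set of $\m$. This preserves the codepth and $\pi^{\ge2}(R)$, and it divides $P^R_k(t)$ by a power of $1+t$. So we may assume that $\depth R=0$ and that $R$ is a quotient of a regular local ring $Q$ of dimension $c=\edim R=\codepth R$.

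Let $F$ be a DG algebra resolution of $R$ over $Q$ with $F_0=Q$. Put $\bar F=k\ot_QF$ and $B=\bar F/(\bar F_{>c}+\partial\bar F_{c+1})$. There are quasi-isomorphisms of DG algebras
\[
K^R\longleftarrow K^Q\ot_QF\longrightarrow\bar F\longrightarrow B.
\]
Here $B_0=k$ and $\partial B_1=0$. For degree reasons $(B_{>0})^c=(B_1)^c$, and this is the subspace $H_1(B)^c$ of $H_c(B)\subseteq B_c$. It is zero by Theorem \ref{nonci}(2). So the powers of $B_{>0}$ filter $B$ in $c$ steps, with quotients that are sums of shifts of $k$.

Transport this filtration along the quasi-isomorphisms and restrict scalars to $R$. We get morphisms $0=K^{(c)}\to\dots\to K^{(0)}=K^R$ whose cones are sums of shifts of $k$. Now take $C_0=K^R$. Since $C_{i+1}\to C_i$ is zero on $H^*$, induction shows that $C_i\to K^R$ factors through $K^{(i)}$. Thus $C_c\to K^R$ is zero.

A nonzero socle element of $R$ defines a morphism $k[c]\to K^R$ that is nonzero in homology. If $\nu(R)\ge c-1$, it factors through $C_c$ by Proposition \ref{depth} and Lemma \ref{tower}. This is a contradiction.
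\end{proof}

\begin{theorem}\label{bound}
Let $R$ be generalized Golod and not a complete intersection. Every module of curvature at most one has complexity at most $\nu(R)\le\codepth R-2$. If $\Tor^R_i(M,N)=0$ for $i\gg0$ and $\cx_RM\le\cx_RN$, then $(1)$ or $(2)$ of Theorem \ref{inbound} holds.
\end{theorem}

\begin{proof}
Suppose that $\curv_RL\le1$, and let $e\ge0$ be the order of the pole of $P^R_L(t)$ at $1$. Since $|P^R_L(t)|\le P^R_L(|t|)$ for $|t|<1$, all poles on the unit circle have order at most $e$. Partial fractions then give $\cx_RL=e$. By Theorem \ref{avr} we have $e\le\nu(R)$, and Proposition \ref{nu} completes the first assertion.

Theorem \ref{SG} now gives $\cx_RM\le\nu(R)$, and it gives (2) if $\curv_RN>1$. Assume that $\curv_RN\le1$. If $\pd_RM<\infty$, then (1) holds by the first assertion. Otherwise replace $M$ by a high syzygy, so that all positive Tor modules vanish. Then $P^R_{M\ot_RN}=P^R_MP^R_N$ has a pole of order $\cx_RM+\cx_RN$ at $1$, and (1) follows from Theorem \ref{avr}.
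\end{proof}

\begin{example}\label{sharp}
For $c\ge2$ let
\[
R=k[x,y]/(x,y)^2\ot k[z_1,\dots,z_{c-2}]/(z_1^2,\dots,z_{c-2}^2).
\]
The case $c=4$ appears in \cite[Example 3.7]{SG}. The first factor is Golod and has the same $\pi^{>2}$ as $R$, so $R$ is generalized Golod. It has codepth $c$ and $P^R_k(t)=(1-2t)^{-1}(1-t)^{2-c}$, so $\nu(R)=c-2$.

For $a+b\le c-2$, let $M=R/(z_1,\dots,z_a)$, and let $N$ be $R/(z_{a+1},\dots,z_{a+b})$ or $R/(x,y)$. By the K\"unneth formula $\Tor^R_{>0}(M,N)=0$. The pairs of complexities are $(a,b)$ and $(a,\infty)$. This completes the proof of Theorem \ref{inbound}.
\end{example}

\subsection{An exact complex of period four}

For the rest of this section $k$ is infinite and has characteristic different from $2$. Let $\Lambda$ be the exterior algebra on $e_1,\dots,e_7$, and let $\iota_i$ be the contraction with $\iota_i(e_j)=\delta_{ij}$. The letter $I$ ranges over the three-element subsets of $\{1,\dots,7\}$, and $e_I\in\Lambda^3$ is the corresponding monomial. With commuting variables $a_i$ and $u_I$, put
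\[
\partial=\sum_ia_i\iota_i,\qquad x=\sum_Iu_Ie_I .
\]
Let $\A$ be the quotient of $k[a_i,u_I]$ by the coefficients of $\partial(x)$; these are bilinear in $a$ and $u$. Put $\n=(a_i,u_I)\A$ and $Q=k[a_1,\dots,a_7]=\A/(u)$.

For an $\A$-module $N$, the operator $d=\partial+x$ on $\Lambda\ot N$ satisfies $d^2=0$, where $x$ acts by left multiplication. For $j\in\ZZ/4$ let $\Lambda_{[j]}=\bigoplus_{i\equiv j}\Lambda^i$. These spaces have dimensions $36,28,28,36$ for $j=0,1,2,3$, and $d$ maps $\Lambda_{[j]}\ot N$ to $\Lambda_{[j-1]}\ot N$.

\begin{theorem}\label{ring}
There is a finite dimensional local $\A$-algebra $(R,\m,k)$, with $\n R\subseteq\m$, such that:
\begin{enumerate}
\item the complex $(\Lambda\ot R,d)$ is exact;
\item $\soc R\not\subseteq\m^3$, and $R$ is not Gorenstein;
\item $R$ is generalized Golod of level at most $4$.
\end{enumerate}
\end{theorem}

We assemble $R$ from modules for which the homology of $d$ comes only from generators and from socle elements. We then cancel the two kinds of homology by letting the variables map generators to the socle.

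Let $G$ be the group of signed permutations of $e_1,\dots,e_7$. It acts on $\A$ so that $\partial$ and $x$ are invariant. Sign changes act on distinct monomials of $\Lambda$ by distinct characters. Hence \emph{every $G$-stable subspace of $\Lambda$ is a sum of some of the $\Lambda^i$}, and this remains true after extending $k$.

\begin{definition}{\rm(Configurations)}
A \emph{configuration} $\cc$ consists of finite dimensional representations $V$, $Y$ of $G$, together with $G$-stable, $\ZZ/4$-graded subspaces $T\subseteq\Lambda\ot V$ and $B\subseteq\Lambda\ot Y$. Put $S=(\Lambda\ot Y)/B$. We call $\cc$ \emph{balanced} if $\dim T_j=\dim S_{j-1}$ for all $j\in\ZZ/4$. We call it \emph{solvable} if some map
\begin{equation}\label{phi}
\Phi=\sum_i\iota_i\ot\alpha_i+\sum_Ie_I\ot\beta_I,\qquad \alpha_i,\beta_I\in\Hom_k(V,Y),
\end{equation}
induces an isomorphism $T\to S$. The map $\Phi$ need not be equivariant. Direct sums of solvable configurations are solvable.
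\end{definition}

\begin{definition}{\rm(Blocks)}
A \emph{block} is a finite dimensional $G$-equivariant $\A$-module $N$ with the following $G$-compatible data:
\begin{enumerate}
\item a $\ZZ/4$-grading by \emph{weights}, in which all $a_i$ and $u_I$ have weight $1$;
\item a weight-preserving surjection $p\colon N\to V$ onto a space of weight $0$, with $p(\n N)=0$;
\item a subspace $Y\subseteq N$ of weight $1$, with $\n Y=0$.
\end{enumerate}
We require that every $d$-cycle in $\Lambda\ot\ker p$ lie in $\im d+\Lambda\ot Y$. The configuration $\cc(N)$ is given by $T=p(\ker d)$ and $B=(\Lambda\ot Y)\cap\im d$. A block is \emph{uniform} if its four weight spaces have the same dimension.
\end{definition}

For every block there is an exact sequence
\begin{equation}\label{ses}
0\to S\to H(\Lambda\ot N,d)\to T\to0 .
\end{equation}
Fix $j$, and let $N_{[w]}$ be the space of weight $w$. The spaces $\Lambda_{[j-w]}\ot N_{[w]}$ form a complex indexed by $w\in\ZZ/4$. Its homology is $T_j$ for $w=0$, is $S_{j-1}$ for $w=1$, and is zero otherwise. If $N$ is uniform, its Euler characteristic is zero. So \emph{uniform blocks have balanced configurations}.

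We use the following blocks.

\smallskip
(a) The module $k$ gives a block $k^+$ with $V=k$, $Y=0$, and a block $k^-$ with $V=0$, $Y=k$.

\smallskip
(b) Let $N=N_0\oplus\dots\oplus N_5$ be an equivariant graded $Q$-module whose Koszul complex is exact at $\Lambda\ot N_i$ for $1\le i\le4$. It is a block with $V=N_0$, $Y=N_5$ and weight equal to degree. Examples are the modules $(a)^q/(a)^{q+6}$ and their $k$-duals, regraded to start in degree $0$.

Another example comes from Theorem \ref{pure} with degrees $(0,1,2,3,9,10,11,12)$. Take such a $Q$-module, and let $P$ be the direct sum of its twists by all elements of $G$. Then $P$ is equivariant and has a pure resolution with the same degrees. For some positive integer $\mu$, its Betti numbers and its Hilbert function are
\[
\mu\cdot(14,63,99,55,55,99,63,14)\qquad\text{and}\qquad\mu\cdot(14,35,50,50,35,14).
\]
Its $i$-th Koszul homology comes from $\Lambda^i\ot P_0$ for $i\le3$ and from $\Lambda^i\ot P_5$ for $i\ge4$. Its weight spaces have dimensions $\mu\cdot(49,49,50,50)$.

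\smallskip
(c) Let $A=\A/((u)\n^2+\n^7)$, and give its degree $i$ part weight $i-1$. Let $Y_A$ be the ideal $((u)\n+\n^6)A$. It lies in degrees $2$ and $6$ and is killed by $\n$.

\begin{lemma}\label{unit}
The module $A$ is a block with $V=0$ and $Y=Y_A$. Its maximal ideal $A_+$ is a block with $V=A_1$ and $Y=Y_A$.
\end{lemma}

\begin{proof}
Let $\omega\in\Lambda\ot A_i$ be a $d$-cycle. If $i=0$, then $\partial\omega=0$ makes $\omega$ a scalar, and $x\omega=0$ gives $\omega=0$. If $i=6$, then $\omega\in\Lambda\ot Y_A$.

Let $1\le i\le5$. The image of $\omega$ in $\Lambda\ot Q/(a)^7$ is a Koszul cycle, so it equals $\partial\eta$ with $\eta\in\Lambda\ot Q_{i-1}$. After subtracting $d\eta$, we may assume that $\omega\in\Lambda\ot(u)$. For $i\ge2$ this puts $\omega$ in $\Lambda\ot Y_A$, which proves the claim for $A_+$.

It remains to treat $\omega=\sum u_I\omega_I$ with $\omega_I\in\Lambda$. Since $A_2=\A_2$ is bigraded, we have $\partial\omega=0$ and $x\omega=0$ in $\Lambda\ot\A$. Fix $I$ and $j\notin I$. Sending $u_I$ and $a_j$ to $1$ and the other variables to $0$ defines a homomorphism $\A\to k$. It shows that $\iota_j\omega_I=0$. So $\omega_I$ involves only the $e_i$ with $i\in I$.

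For disjoint $I$ and $I'$, the coefficient of $u_Iu_{I'}$ in $x\omega$ gives $e_I\omega_{I'}+e_{I'}\omega_I=0$. Comparing monomials, we get $\omega_I=c_Ie_I$ and $\omega_{I'}=c_{I'}e_{I'}$ with $c_I=c_{I'}\in k$. Two triples that differ in one element are disjoint from a common triple. So all $c_I$ equal one scalar $c$, and $\omega=cx=d(c)$.
\end{proof}

Call a block \emph{small} if it is a direct sum of blocks of types (a) and (b) and of copies of $A_+$. Small blocks are killed by $(u)\n+\n^6$. Moreover, for a small block $N$,
\begin{equation}\label{koszul}
\text{every $\partial$-cycle in $\Lambda\ot\ker p$ lies in $\partial(\Lambda\ot N)+\Lambda\ot Y$.}
\end{equation}
For types (a) and (b) this holds because $d=\partial$. For $A_+$, use the argument for $i\ge2$ above with $\partial$ in place of $d$.

\begin{lemma}\label{uniform}
For every block $N$ there is a small block $D$ such that $N\oplus D$ is uniform.
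\end{lemma}

\begin{proof}
Let $w_0,\dots,w_3$ denote the dimensions of the weight spaces. For $(a)^q/(a)^{q+6}$, the difference $w_3-w_2$ is $56$ when $q=0$ and $1287$ when $q=5$. The duals give the opposite values. Since $56$ and $1287$ are coprime, adding such blocks to $N$ achieves $w_2=w_3$. Adding enough copies of $P$ then achieves $w_0,w_1\le w_2=w_3$. Finally add copies of $k^+$ and $k^-$.
\end{proof}

The block $P^\sharp=P\oplus(k^+)^\mu\oplus(k^-)^\mu$ is uniform. Its spaces $T$ and $S$ are graded by exterior degree, with the following dimensions.
\begin{equation}\label{table}
\begin{array}{c|cccccccc}
i&0&1&2&3&4&5&6&7\\\hline
\mu^{-1}\dim T^i&15&70&120&90&35&21&7&1\\
\mu^{-1}\dim S^i&1&7&21&35&90&120&70&15
\end{array}
\end{equation}

\begin{lemma}\label{solve}
Let $\cc$ be a balanced configuration and let $n\ge\dim T(\cc)$. Then the direct sum of $r$ copies of $\cc\oplus\cc(P^\sharp)^{n}$ is solvable for every sufficiently large $r$.
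\end{lemma}

\begin{proof}
Let $V,Y,T,S$ belong to $\cc\oplus\cc(P^\sharp)^n$. Bijectivity in each degree $j\in\ZZ/4$ is a Zariski open condition on $\Phi$. As $k$ is infinite, we may treat one $j$ at a time. Let $\X\subseteq\Hom_k(T_j,S_{j-1})$ consist of the maps induced by \eqref{phi}. For $r$ copies of the configuration, the corresponding space is $\X\ot\operatorname{Mat}_r(k)$. By Theorem \ref{blow}, it suffices to show, over the algebraic closure, that $f(Z)=\dim Z-\dim\X Z$ is never positive.

One has $f(Z+Z')+f(Z\cap Z')\ge f(Z)+f(Z')$. So there is a largest subspace $Z\subseteq T_j$ at which $f$ is maximal. It is $G$-stable, because $\X$ is. We may assume that $Z\ne0$. Let $L\subseteq\Lambda_{[j]}$ be the smallest subspace with $Z\subseteq L\ot V$. It is $G$-stable, hence a sum of some of the $\Lambda^i$. Since the maps $\alpha_i$ and $\beta_I$ are arbitrary, $\X Z$ is the image in $S$ of $L'\ot Y$, where
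\[
L'=\sum_i\iota_iL+\sum_Ie_IL.
\]

If $L$ contains some $\Lambda^i$ with $1\le i\le4$, then $L'=\Lambda^{i-1}\oplus\Lambda^{i+3}=\Lambda_{[j-1]}$. In this case $\X Z=S_{j-1}$, so $f(Z)\le0$ because the configuration is balanced.

Otherwise $L$ is $\Lambda^0$, $\Lambda^5$, $\Lambda^6$ or $\Lambda^7$, and $L'$ is respectively $\Lambda^3$, $\Lambda^4$, $\Lambda^5$ or $\Lambda^6$. By \eqref{table}, we have $\dim Z\le n+n\mu t$ and $\dim\X Z\ge n\mu s$, where $(t,s)$ is respectively
\[
(15,35),\quad(21,90),\quad(7,120),\quad(1,70).
\]
Again $f(Z)\le0$.
\end{proof}

To obtain a ring we need a block that contains $A$ exactly once.

\begin{lemma}\label{once}
There is a small block $D$ such that $\cc(A\oplus D)$ is solvable.
\end{lemma}

\begin{proof}
By Lemma \ref{uniform}, choose small blocks $D_1$ and $D_2$ such that $N_1=A\oplus D_1$ and $N_2=A_+\oplus D_1\oplus D_2$ are uniform. The blocks $A$ and $A_+$ have the same $Y$, and for degree reasons the same $B$. Since $A$ has $V=0$, the configuration $\cc(A)$ is a direct summand of $\cc(A_+)$. Hence $\cc(N_2)=\cc(N_1)\oplus\cc'$ for some $\cc'$. This $\cc'$ is balanced, because $\cc(N_1)$ and $\cc(N_2)$ are.

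Put $D=D_1\oplus N_2^{r}\oplus(P^\sharp)^{(2r+1)n}$. This block is small, and
\[
\cc(A\oplus D)=\bigl(\cc(N_1)\oplus\cc(P^\sharp)^n\bigr)^{r+1}\oplus\bigl(\cc'\oplus\cc(P^\sharp)^n\bigr)^{r}.
\]
Choose $n$ large and then $r$ large, and apply Lemma \ref{solve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Let $N=A\oplus D$ be as in Lemma \ref{once}, with data $p,V,Y$. Choose $\Phi$ as in \eqref{phi} inducing an isomorphism $T\to S$.

\emph{Step 1: an exact complex.} For $\lambda\in k$, consider the operators $a_i+\lambda\alpha_ip$ and $u_I+\lambda\beta_Ip$ on $N$. We have $p(\n N)=0$, $\n Y=0$ and $p(Y)=0$. So a product of two or more of these operators equals the corresponding product of the original ones. They therefore define a new $\A$-module $N_\lambda$, with differential $d_\lambda=d+\lambda\Phi p$ on $\Lambda\ot N$.

Choose a complement $W$ of $\ker d$ in $\Lambda\ot N$, and a subspace $\widetilde T\subseteq\ker d$ that maps isomorphically onto $T$. Consider the map
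\[
W\oplus\widetilde T\to\Lambda\ot N,\qquad(w,t)\mapsto d_\lambda w+\Phi p(t).
\]
By \eqref{ses} it is injective for $\lambda=0$, and hence for some $\lambda\ne0$, which we now fix. Its image lies in $\im d_\lambda$, because $\Phi p(t)=d_\lambda(t/\lambda)$. Thus
\[
\rk d_\lambda\ge\rk d+\dim T=\tfrac12\dim(\Lambda\ot N),
\]
where the equality follows from \eqref{ses} and $\dim S=\dim T$. Since $d_\lambda^2=0$, the complex $\Lambda\ot N_\lambda$ is exact.

\emph{Step 2: the ring.} The module $N_\lambda$ is the sum of its submodules $A$ and $D'=Y_A\oplus D$, which meet in $Y_A$. Elements of $\n^2$ act as they did on $N$, so $D'$ is killed by $(u)\n+\n^6$. In other words, $D'$ is an $A$-module with $Y_AD'=0$. Hence $\{(\sigma,-\sigma):\sigma\in Y_A\}$ is an ideal of the trivial extension $A\ltimes D'$. Let $R$ be the quotient by this ideal.

Then $R$ is local, its maximal ideal is $\m=A_+\oplus D$, and $R\cong N_\lambda$ as an $\A$-module. This proves (1). The elements $u_I^2$ are linearly independent and lie in $\soc R$. They do not lie in $\m^3$, since $\m^3\subseteq A_{\ge3}\oplus D$. This proves (2).

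\emph{Step 3: killing $x$.} From now on $\partial$ and $d$ refer to $R$. The element $x$ is a cycle in the Koszul complex $(\Lambda\ot R,\partial)$. Adjoin a divided power variable $z$ of degree $4$ to kill it:
\[
C=(\Lambda\ot R)\langle z\mid\partial z=x\rangle .
\]
Put $J=A_{\ge2}\oplus\ker(p|_D)$, so that $\m^2+Y\subseteq J\subseteq\m$. We claim that every cycle in $JC$ lies in $\partial(\m C)$.

First let $s\in\Lambda^i\ot Y$. By (1), $s=d\omega$ with $\omega=\sum\omega_l$, where $\omega_l\in\Lambda^l\ot R$ and $l\equiv i+1\pmod4$. The map $d\colon\Lambda\ot A_0\to\Lambda\ot A_1$ is injective, $d(\Lambda\ot\m)\subseteq\Lambda\ot J$, and $A_1\cap J=0$. Hence $\omega\in\Lambda\ot\m$. With the convention that negative divided powers are zero,
\[
z^{(h)}s=\partial\Bigl(\sum_lz^{(h+(i+1-l)/4)}\omega_l\Bigr).
\]
Thus $YC\subseteq\partial(\m C)$.

Now let $\xi=\sum_{j\le h}z^{(j)}\xi_j$ be a cycle with $\xi_j\in\Lambda\ot J$. Then $\partial\xi_h=0$. The Koszul differentials of $N$ and $N_\lambda$ agree on $\Lambda\ot J$, and their difference takes values in $\Lambda\ot Y$. So \eqref{koszul}, applied to the small block $A_+\oplus D$, gives $\xi_h=\partial\eta+s$ with $\eta\in\Lambda\ot\m$ and $s\in\Lambda\ot Y$. The element $\xi-\partial(z^{(h)}\eta)-z^{(h)}s$ is a cycle in $JC$ of smaller degree in $z$. The claim follows by induction.

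\emph{Step 4: $C$ is part of an acyclic closure.} The $a_i$ and $u_I$ are linearly independent modulo $\m^2$. Extend them to a minimal generating set of $\m$, and form $U'=R\langle X_{\le3}\rangle$ with $e_1,\dots,e_7\in X_1$. We show that $x$ is not a boundary in $U'$.

As $\partial U'\subseteq\m U'$, the differential induces a map $U'/\m U'\to\m U'/\m^2U'$. It has the form $\sum_gg\ot\theta_g$, where $g$ runs over the chosen generators and each $\theta_g$ is a derivation of degree $-1$ of $U'/\m U'$. Suppose that $x=\partial w$, and put $u=u_{\{1,2,3\}}$. Then $\theta_{a_i}\bar w=0$ for all $i$, and $\theta_u\bar w=e_1e_2e_3$. So the graded commutator
\[
\Theta=[\theta_{a_1},[\theta_{a_2},[\theta_{a_3},\theta_u]]]
\]
satisfies $\Theta\bar w=\theta_{a_1}\theta_{a_2}\theta_{a_3}\theta_u\bar w=\pm1$. On the other hand, $\Theta$ is a derivation of degree $-4$. Since $2$ is invertible, $\bar w$ is a linear combination of products of variables of degree at most $3$. Hence $\Theta\bar w=0$, a contradiction.

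So the class of $x$ belongs to a basis of $H_3(U')$, and we may take $z\in X_4$.

\emph{Step 5: the Massey operation.} Write $U=R\langle X_{\le4}\rangle=\bigoplus_vCv$, where $v$ runs over the divided power monomials in the variables other than $e_1,\dots,e_7,z$. Each $\partial v$ lies in $\sum_{|v'|<|v|}\m Cv'$.

Let $\xi$ be a cycle in $JU$. The coefficients in $\xi$ of the monomials $v$ of largest degree are cycles in $JC$. By Step 3 they have the form $\partial\eta_v$ with $\eta_v\in\m C$. Then $\xi-\partial(\sum\eta_vv)$ is a cycle in $JU$ that involves only monomials of smaller degree. By induction, every cycle in $JU$ lies in $\partial(\m U)$.

Every cycle of positive degree in $U$ is a boundary in $R\langle X\rangle$, so it lies in $\m U$. We can now construct the function $\gamma$ of Definition \ref{gg}, with values in $\m U$, by induction on $n$. The right side of its defining equation is a cycle in $\m^2U\subseteq JU$, so it is the boundary of an element of $\m U$. (This last step is the classical argument of Golod and Levin; see \cite{Lev}.) This proves (3).
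\end{proof}

\subsection{Failure of Tor-persistence}

\begin{proposition}\label{self}
Let $(R,\m,k)$ be a local $\A$-algebra with $\n R\subseteq\m$ such that $(\Lambda\ot R,d)$ is exact. Then $R'=R[y]/(y^2)$ has a module $M$ with $\Tor^{R'}_i(M,M)=0$ for all $i>0$ and $\beta_i^{R'}(M)=128$ for all $i\ge0$.
\end{proposition}

\begin{proof}
In degrees at least $4$, the complex $C=(\Lambda\ot R)\langle z\mid\partial z=x\rangle$ agrees with the periodic complex $(\Lambda_{[j]}\ot R,d)$. So $H_j(C)=0$ for $j\ge5$.

Let $K$ be the Koszul complex on $y,a_1,\dots,a_7$ over $R'$, with $\partial e_0=y$. It contains the cycles $ye_0$ and $x$, of degrees $1$ and $3$. Let $k[p_1,p_2]$ be a polynomial ring with $|p_1|=2$ and $|p_2|=4$. For a finitely generated graded module $W$ over it, let $W^\vee$ be the graded $k$-dual, with $\Hom_k(W_j,k)$ in homological degree $j$. Define
\[
F(W)=\bigl(K\ot W^\vee,\ \partial\ot1+ye_0\ot p_1+x\ot p_2\bigr).
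\]
This is a DG $K$-module and a minimal complex of finite free $R'$-modules. The contravariant functor $W\mapsto F(W)$ is exact.

The dual of a polynomial ring is a divided power algebra. Therefore
\[
F(k[p_1,p_2])\cong C\ot C',\qquad C'=\bigl(k[y]/(y^2)\bigr)\langle e_0,z'\mid\partial e_0=y,\ \partial z'=ye_0\rangle .
\]
Here $C'$ is the acyclic closure of $k$ over $k[y]/(y^2)$. So $F(k[p_1,p_2])$ has bounded homology. By Hilbert's syzygy theorem, so does $F(W)$ for every finitely generated $W$.

Let $F=F(k[\tau])$, where $|\tau|=2$ and $p_1$, $p_2$ act as $\tau$, $\tau^2$. Then
\[
F\ot_KF\cong F(k[\tau_1,\tau_2]),\qquad p_1=\tau_1+\tau_2,\quad p_2=\tau_1^2+\tau_2^2 .
\]
Since $2$ is invertible, $p_1$ and $p_2$ generate the symmetric polynomials. So $k[\tau_1,\tau_2]$ is finite over $k[p_1,p_2]$. Thus both $F$ and $F\ot_KF$ have bounded homology.

The kernel $\mathfrak j$ of the multiplication map $K\ot_{R'}K\to K$ is generated by the eight exterior cycles $e_i\ot1-1\ot e_i$. It is nilpotent, and each $\mathfrak j^n/\mathfrak j^{n+1}$ is a finite sum of shifts of $K$. As a graded module, $F\ot_{R'}F$ is free over $K\ot_{R'}K$. Its $\mathfrak j$-adic filtration is therefore finite, with quotients that are finite sums of shifts of $F\ot_KF$. Hence $F\ot_{R'}F$ has bounded homology.

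For $j\ge7$, the module $F_j$ is the even or the odd part of $K$, so it has rank $128$. For $j\ge8$, the differential $F_j\to F_{j-1}$ is $\partial+ye_0+x$. Take $s\ge7$ with $H_{>s}(F)=0$, and let $M$ be the cokernel of $F_{s+1}\to F_s$. Then $F_{\ge s}$ is a shifted minimal resolution of $M$, of period two.

The complex $F_{<s}$ is perfect, and $F$ and $F\ot_{R'}F$ have bounded homology. So the exact sequence $0\to F_{<s}\to F\to F_{\ge s}\to0$ shows that $F_{\ge s}\ot_{R'}F_{\ge s}$ has bounded homology. Thus $\Tor_i^{R'}(M,M)=0$ for $i\gg0$. By periodicity this holds for all $i>0$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be as in Theorem \ref{ring}. Then $R'=R[y]/(y^2)$ is an Artinian generalized Golod ring, and it has a module as in Theorem \ref{inmain}.
\end{theorem}

\begin{proof}
An acyclic closure of $k$ over $R'$ is $R\langle X\rangle\ot C'$, with $C'$ as in the preceding proof. Its subalgebra on the variables of degree at most $4$ is $U\ot C'$, where $U=R\langle X_{\le4}\rangle$. The inclusion $U\to U\ot C'$ is a quasi-isomorphism of DG algebras. So the trivial Massey operation of $U$ is also one for $U\ot C'$. Proposition \ref{self} supplies the module.
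\end{proof}

\section{Applications}\label{appl}

We begin with a positive consequence of Theorem \ref{inbound}. It gives the bound of Lyle and Monta\~no \cite[Theorem 4.3]{LM} under a hypothesis that does not involve the multiplicity.

\begin{corollary}\label{small}
Let $R$ be generalized Golod and not a complete intersection. Assume that $\nu(R)\le1$; this holds whenever $\soc R\not\subseteq\m^3$. If $\Tor^R_i(M,N)=0$ for $i\gg0$, then $M$ or $N$ has bounded Betti numbers. Moreover, $R$ is Tor-persistent.
\end{corollary}

\begin{proof}
The statement about the socle follows from Proposition \ref{nu}. Theorem \ref{bound} gives $\min\{\cx_RM,\cx_RN\}\le1$. For $M=N$ it gives $2\cx_RM\le1$, so $\pd_RM<\infty$.
\end{proof}

In \cite[\S2]{AINS} it is asked whether Tor-persistence passes from a local ring to its quotient by a regular sequence. This is proved there when the residue field is algebraically closed and no nonzero module has constant Betti numbers. The general answer is negative.

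\begin{corollary}\label{deform}
Let $R$ be as in Theorem \ref{ring}. Then $R$ and $R[[y]]$ are Tor-persistent, but $R'=R[[y]]/(y^2)$ is not. Moreover $\nu(R)=1$ and $\nu(R')=2$.
\end{corollary}

\begin{proof}
Theorem \ref{ring}(2) and Proposition \ref{nu} give $\nu(R)\le1$. The ring $R[[y]]$ has the same $\pi^{\ge2}$ and the same $\nu$ as $R$. So Corollary \ref{small} applies to both rings. By Theorem \ref{main}, $R'$ is not Tor-persistent, and hence $\nu(R')\ge2$. Finally, $P^{R'}_k(t)=P^R_k(t)/(1-t)$ gives $\nu(R')=\nu(R)+1$.
\end{proof}

Kimura \cite[Theorem 2.2]{Kim} recently showed that over any local ring the ratios $\beta_{n+1}/\beta_n$ are eventually bounded below by a positive constant, for all modules of infinite projective dimension. The next result shows that this constant cannot always be taken to be $1$.

\begin{corollary}\label{betti}
The ring $R$ of Theorem \ref{ring} has a module of period four with Betti sequence $36,28,28,36,36,28,28,36,\dots$
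\end{corollary}

\begin{proof}
The complex $(\Lambda_{[j]}\ot R,d)_{j\ge0}$ is minimal and is exact in positive degrees.
\end{proof}

\begin{corollary}\label{gor}
Over every infinite field of characteristic different from $2$, there is an Artinian Gorenstein local algebra with a module as in Corollary \ref{betti}. There is also one that is not Tor-persistent.
\end{corollary}

\begin{proof}
Let $R$ be as in Theorem \ref{ring} and put $R^\vee=\Hom_k(R,k)$. Pair $\Lambda\ot R^\vee$ with $\Lambda\ot R$ by evaluation and by the coefficient of $e_1\cdots e_7$ in the product. For $\alpha\in\Lambda^i\ot R^\vee$ one has
\[
\langle(\partial+x)\alpha,\beta\rangle=(-1)^{i+1}\langle\alpha,(\partial-x)\beta\rangle .
\]
Extend scalars and choose $\zeta$ with $\zeta^4=-1$. Scaling $\Lambda^i$ by $\zeta^i$ conjugates $\partial-x$ to $\zeta^{-1}(\partial+x)$. So $\partial-x$ is exact on $\Lambda\ot R$, and hence $d$ is exact on $\Lambda\ot R^\vee$.

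Thus $d$ is exact on $\Lambda\ot(R\ltimes R^\vee)$. The rings $R\ltimes R^\vee$ and $(R\ltimes R^\vee)[y]/(y^2)$ are Gorenstein. The first has a module as in Corollary \ref{betti}, and Proposition \ref{self} shows that the second is not Tor-persistent.
\end{proof}

Shekhar and Gupta \cite[Question 3.9]{SG} ask whether the second assertion of Theorem \ref{SG} holds over every local ring. The tensor product construction of \cite[Proposition 3.7]{AINS} shows that it does not. So the generalized Golod hypothesis cannot be dropped from Theorem \ref{inbound} either.

\begin{example}
Let $R=k[x,y]/(x,y)^2\ot k[z,w]/(z,w)^2$, $M=R/(x,y)$ and $N=R/(z,w)$. By the K\"unneth formula $\Tor^R_{>0}(M,N)=0$, while $\beta^R_n(M)=\beta^R_n(N)=2^n$.
\end{example}

We leave two problems open. The proof of Proposition \ref{self} breaks down in characteristic two, where $\tau_1^2+\tau_2^2=(\tau_1+\tau_2)^2$. Also, our examples do not decide the Auslander--Reiten conjecture, since a nonfree periodic module has nonzero self-extensions in arbitrarily high degrees.

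\begin{question}
Is every local ring of characteristic two Tor-persistent?
\end{question}

\begin{question}
Let $R$ be generalized Golod, and suppose that $\Ext^i_R(M,M\oplus R)=0$ for all $i>0$. Must $M$ be free?
\end{question}

\end{document}
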